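\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\G}{\Gamma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Bannai--Ito conjecture in commutative schemes]{The Bannai--Ito conjecture for $t$-walk-regular graphs in commutative association schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Tutte and Weiss, a finite graph with valency at least three cannot be $t$-arc-transitive for large $t$. We prove an analogue that makes no assumption on automorphisms. If a connected graph with valency $k\geq 3$ is a union of relations of a commutative association scheme, then it can be $t$-walk-regular only for $t$ below a bound that depends on $k$. This remains true if one only asks that its intersection numbers are well-defined up to distance $t$. In particular, the girth of such a graph is bounded by a function of its valency. For metric schemes the result is the Bannai--Ito conjecture on distance-regular graphs, of which we thus obtain a new and short proof.
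\end{abstract}

\maketitle

\section{Introduction}
Bannai and Ito \cite[p.~237]{BI} conjectured in 1984 that for each $k\geq 3$ there are only finitely many distance-regular graphs with valency $k$. This was known for generalized polygons, by Feit and Higman \cite{FH}, and for distance-transitive graphs (see Cameron \cite{Cam}). Ivanov \cite{Iv} reduced the conjecture to bounding the head, which is the distance up to which the graph looks like a tree of cliques. After a long series of partial results, it was proved by Bang, Dubickas, Koolen, and Moulton \cite{BDKM}. Their proof is a detailed study of the Christoffel numbers of tridiagonal matrices, and so it needs regularity at all distances.

The $t$-walk-regular graphs of Dalf\'o, Fiol, and Garriga \cite{DFG} retain this regularity only up to distance $t$. C\'amara, Van Dam, Koolen, and Park \cite{CDKP} asked which theorems on distance-regular graphs survive in this setting. They extended several, but also pointed out that finiteness is lost: there are infinitely many $7$-walk-regular graphs with valency $4$. Their examples are $7$-arc-transitive, and by the theorems of Tutte \cite{Tu} and Weiss \cite{We} that source ends at $t=7$. The natural form of the Bannai--Ito conjecture for $t$-walk-regular graphs is therefore that $t$ is bounded in terms of the valency. Association schemes are the first place to look, since every $t$-partially metric scheme gives a $t$-walk-regular graph. Van Dam, Koolen, and Park \cite{DKP} studied such schemes with a multiplicity three, and Yamazaki \cite{Ya} studied symmetric schemes with a connected relation of valency three. For general valency we know of no earlier bound on $t$, unless the scheme is metric or comes from a group.

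Here we will prove this form of the conjecture for all commutative association schemes (Theorem \ref{thm:main}). For every $k\geq 3$ there is a number $t(k)$ such that no connected graph with valency $k$ in a commutative scheme has well-defined intersection numbers up to distance $t(k)$. Nothing is assumed about the scheme beyond that distance. It follows that such a graph is not $t(k)$-walk-regular and that its girth is bounded in terms of $k$. We do not use the main theorem of \cite{BDKM}; it is the special case of a metric scheme.

The difficulty is that beyond the head the distribution diagram of the scheme need not be a path. We will show that if this part of the diagram is large, then it contains a region that looks like a lattice. Unless this region is a copy of the head, its relations split into very large rectangles, so their matrices have small rank. On the other hand, we will see that every relation close to the head has large rank. This comparison of ranks is the main new step. It forces the diagram to consist of copies of the head and a bounded remainder. As in \cite{FH,BKM,BDKM}, the final contradiction comes from the fact that conjugate eigenvalues have equal multiplicities; we combine this with Bilu's equidistribution theorem \cite{Bilu}.

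This paper is organized as follows. Section \ref{sec:prelim} contains the definitions and two lemmas on the head. In Section \ref{sec:limits} we study limits of distribution diagrams and find the lattice-like regions. The two bounds on the rank are derived in Section \ref{sec:rank}, and they are used in Section \ref{sec:shape} to determine the shape of the diagram. In Section \ref{sec:main} we prove the main theorem and discuss what remains open.

\section{Preliminaries}\label{sec:prelim}
Let $\G$ be a finite connected graph with $n$ vertices, valency $k$, and adjacency matrix $A$. We write $A_r$ for its distance-$r$ matrix and $m(\theta)$ for the multiplicity of $\theta$ as an eigenvalue. For vertices $x,y$ at distance $r$, let $c_r(x,y)$, $a_r(x,y)$, and $b_r(x,y)$ be the numbers of neighbors of $y$ at distance $r-1$, $r$, and $r+1$ from $x$. We call $\G$ {\em distance-regular up to distance $t$} if its diameter is at least $t$ and, for $r\leq t$, these numbers depend only on $r$. It is {\em $t$-walk-regular} if its diameter is at least $t$ and the number of walks of any given length between two vertices at distance $r\leq t$ depends only on $r$. The second property implies the first \cite[Prop.~3.15]{DvDFGG}. For real matrices we use $\langle M,N\rangle=\tr M^{\top}N$ and the corresponding norm $\|M\|$.

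\subsection{Central graphs}
An {\em association scheme} on a finite set $V$ is a partition of $V\times V$ into relations $R_i$ $(i\in Q)$ such that the diagonal is a relation $R_0$, the transpose of a relation is a relation, and the relation matrices $B_i$ span an algebra. The scheme is {\em commutative} if this algebra is. We call $\G$ {\em central} if $A$ lies in the center of the algebra of some association scheme, which is then kept fixed. Every graph that is a union of relations of a commutative scheme is central, and centrality is all that we will use.

Let $\G$ be central, and write $AB_j=B_jA=\sum_i L_{ij}B_i$. For $(x,y)\in R_i$ this says that
\begin{equation}\label{eq:L}
|\{x'\sim x: (x',y)\in R_j\}|=L_{ij}=|\{y'\sim y:(x,y')\in R_j\}|.
\end{equation}
Moreover, $|R_i|L_{ij}=|R_j|L_{ji}$. The {\em (distribution) diagram} of $\G$ has the elements of $Q$ as its {\em nodes}, and $j$ is a neighbor of $i$ with multiplicity $L_{ij}$. Thus every node has $k$ neighbors, counted with multiplicity. By \eqref{eq:L}, a walk in the diagram can be lifted by moving only $x$, and also by moving only $y$. It follows that $\dist(x,y)$, for $(x,y)\in R_i$, equals the distance $|i|$ from $0$ to $i$ in the diagram.

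Let $b(i)$ and $c(i)$ be the numbers of neighbors $j$ of $i$ with $|j|=|i|+1$ and $|j|=|i|-1$, respectively. As for distance-regular graphs,
\begin{equation}\label{eq:mono}
b(j)\leq b(i)\quad\text{and}\quad c(j)\geq c(i)\qquad\text{if $j$ is a neighbor of $i$ with $|j|=|i|+1$.}
\end{equation}
Indeed, take $(x,y)\in R_i$ and $(x',y)\in R_j$ with $x'\sim x$. A neighbor of $y$ that is farther from $x'$ than $y$ is also farther from $x$, and one that is closer to $x$ is also closer to $x'$.

\subsection{The head}
The graph $\G$ has {\em order $(s,u)$} if every local graph is a disjoint union of $u+1$ cliques of size $s$. Its maximal cliques, of size $s+1$, are then called {\em lines}. We put
$$a=s-1,\qquad b=su,\qquad\text{so that}\quad k=a+b+1,$$
and we always assume that $b\geq 2$. The {\em tree of cliques} $T=T(s,u)$ is the infinite graph of order $(s,u)$ whose point-line incidence graph is a tree. It is distance-transitive, and it covers every graph of order $(s,u)$.

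A walk is {\em reduced} if consecutive edges lie on different lines. Geodesics are reduced, and a reduced walk of positive length has $b$ reduced extensions at either end. The {\em head} $h$ of $\G$ is the largest integer such that all reduced walks of length $h+1$ are geodesics. For $1\leq r\leq h$ we then have $(c_r,a_r,b_r)=(1,a,b)$. Hence $\|A_r\|^2=nkb^{r-1}$ and $A_r=v_r(A)$ for these $r$, where
$$v_1=\theta,\qquad v_2=\theta^2-a\theta-k,\qquad v_{r+1}=(\theta-a)v_r-bv_{r-1}\quad(r\geq 2).$$
For real $\theta$, let $\alpha$ and $\beta$ be the roots of $z^2-(\theta-a)z+b$, with $|\beta|\leq\sqrt b\leq|\alpha|$. Then, for $r\geq1$,
\begin{equation}\label{eq:roots}
v_{r+1}-\alpha v_r=\beta^{r-1}(v_2-\alpha v_1),\qquad v_{r+1}-\beta v_r=\alpha^{r-1}(v_2-\beta v_1).
\end{equation}

Two reduced walks of length $r$ are {\em shifts} of each other if they are the initial and the final part of a reduced walk of length $r+1$.

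\begin{lemma}\label{lem:shift}
Let $\G$ have order $(s,u)$ and let $r\geq 1$. Any two reduced walks of length $r$ are related by a sequence of shifts.
\end{lemma}
\begin{proof}
Two walks with the same last arc are related, since we can continue both in the same way. So it suffices to treat $r=1$. If $u\geq 2$, then two arcs that end in the same vertex have a common successor, and hence all arcs at a vertex are related. If $u=1$, then $s\geq 2$. Two arcs on a line have a common successor if they end in the same vertex, and a common predecessor if they start in the same vertex. As a line has at least three points, all its arcs are related. In both cases the connectivity of $\G$ finishes the proof.
\end{proof}

We call a sequence of distinct nodes $i_0,\dots,i_4$ a {\em strand} if for $q=1,2,3$ the neighbors of $i_q$ are $i_{q-1}$, $i_q$, and $i_{q+1}$, with multiplicities $1$, $a$, and $b$. The next lemma (cf.~\cite[Lemma 2.8]{Ya}) says that the head is made of strands, and that no strand beyond it points away from $0$.

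\begin{lemma}\label{lem:head}
Let $\G$ be a central graph of order $(s,u)$ with head $h$.
\begin{enumerate}[{\rm (i)}]
\item For $r\leq h-1$ there is only one node $i$ with $|i|=r$.
\item If $i_0,\dots,i_4$ is a strand with $|i_q|=|i_0|+q$ for all $q$, then $|i_1|\leq h$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $r\geq1$ and let $z_0,\dots,z_{r+1}$ be a reduced walk. It is a geodesic, and $c_{r+1}=1$. By \eqref{eq:L}, the pairs $(z_0,z_r)$ and $(z_1,z_{r+1})$ are in the same relation. Now apply Lemma \ref{lem:shift}.

(ii) Let $r=|i_1|$ and consider the geodesics whose pair of ends is in $R_{i_1}$. Such a geodesic extends in $b$ ways, at either end, to a geodesic with ends in $R_{i_2}$. These are all its reduced extensions. The only neighbor of $i_2$ at distance $r$ from $0$ is $i_1$, so our set of geodesics is closed under shifts. By Lemma \ref{lem:shift} it contains all reduced walks of length $r$. Therefore all reduced walks of length $r+1$ are geodesics.
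\end{proof}

\section{Limits of distribution diagrams}\label{sec:limits}
We fix $s$ and $u$, a vertex $o$ of $T$, and a geodesic $(x_r)_{r\in\Z}$ in $T$ with $x_0=o$.

Property \eqref{eq:L} makes a diagram behave like a space with nonnegative curvature; it is close to the Ricci-flatness of Chung and Yau \cite{CY}. The arguments in Sections \ref{sec:patterns} and \ref{sec:linear} are modeled on the splitting theorem of Cheeger and Gromoll \cite{CG}. For related uses of Lipschitz harmonic functions on graphs, see \cite{JMR,HM}.

\subsection{Patterns}\label{sec:patterns}
A {\em pattern} is a partition $\kappa$ of $T\times T$ into cells $R_i$ that satisfy \eqref{eq:L} for certain numbers $L_{ij}$. We define its diagram $Q(\kappa)$ as before, and write $\kappa(x,y)$ for the node of the pair $(x,y)$. A function $f$ on the nodes is also regarded as a function on $T\times T$. A central graph of order $(s,u)$ lifts to a pattern with the same diagram. The {\em translates} of a pattern are its images under $\mathrm{Aut}(T)\times\mathrm{Aut}(T)$.

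A sequence of patterns $\kappa_\nu$ {\em converges} to $\kappa$ if on every finite subset of $T\times T$ the partition $\kappa_\nu$ eventually agrees with $\kappa$. Every sequence has a convergent subsequence, and the limit is a pattern. Functions on the nodes can be carried along, provided that they vanish at $(o,o)$ and have uniformly bounded differences between neighbors. We will pass to subsequences and subtract constants for this purpose without further comment.

We say that a finite set $W$ of nodes {\em occurs} in another diagram if $W$ and its neighbors can be mapped injectively into that diagram, in such a way that the multiset of neighbors of each node of $W$ is preserved. If $\kappa_\nu\to\kappa$, then every finite set of nodes of $Q(\kappa)$ occurs in $Q(\kappa_\nu)$ for all large $\nu$. To see this, choose a pair from each of the cells involved.

A real function $\delta$ on the nodes is {\em Lipschitz} if its values at neighbors differ by at most $1$. It is {\em tight} if, moreover,
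$$\delta(x_{r+1},y)=\delta(x_r,y)+1\qquad\text{for all $r\in\Z$ and all $y\in T$.}$$

\begin{lemma}\label{lem:tight}
Let $\kappa$ be a pattern. Let $P_\nu$ be paths in $Q(\kappa)$ whose lengths tend to infinity, and let $\delta_\nu$ be an integer-valued Lipschitz function that increases at each step of $P_\nu$. Then a subsequence of the $(\kappa,\delta_\nu)$ has translates that converge to a pattern with a tight function. They can be chosen so that for every $R$ the nodes of $(x_{-R},o),\dots,(x_R,o)$ eventually form a segment of $P_\nu$.
\end{lemma}
\begin{proof}
Lift $P_\nu$ to pairs $(z_0,y),(z_1,y),\dots$; then $z_0,z_1,\dots$ is a geodesic in $T$. If $\dist(y,y')\leq R$, then $\delta_\nu(z_r,y')-\delta_\nu(z_r,y)$ is an integer in $[-R,R]$ that does not increase with $r$. So it changes at most $2R$ times. If $\nu$ is large, then there is a segment of length $2R$ on which it is constant for each of these $y'$. Translate this segment to $x_{-R},\dots,x_R$ and $y$ to $o$, and let $R\to\infty$.
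\end{proof}

\subsection{Linear functions}\label{sec:linear}
Let $f$ be a function from the nodes to $\R^d$. Its {\em increments} at $i$ are the $k$ vectors $f(j)-f(i)$, where $j$ runs over the neighbors of $i$. We call $f$ {\em linear} if the multiset $S$ of increments is the same at all nodes. Note that then $\sigma\in S$ implies $-\sigma\in S$, although the multiplicities may differ. The following is a discrete Bochner identity.

\begin{lemma}\label{lem:square}
Suppose that $f$ is defined on the nodes within distance two of $i$, and has the same multiset of increments at $i$ and at all neighbors of $i$. If $(x,y)\in R_i$, $x'\sim x$, and $y'\sim y$, then
$$f(x',y')+f(x,y)=f(x',y)+f(x,y').$$
\end{lemma}
\begin{proof}
Put $p=f(x',y')-f(x',y)$ and $q=f(x,y')-f(x,y)$, and sum over all $k^2$ pairs $(x',y')$. Then $\sum|p|^2=\sum|q|^2$, since both equal $k\sum_{\sigma\in S}|\sigma|^2$. The increments at $(x,y')$ and at $(x,y)$ have the same sum, so $\sum_{x'}p=kq$ for each $y'$. Hence $\sum\langle p,q\rangle=\sum|q|^2$, and $\sum|p-q|^2=0$.
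\end{proof}

Thus a linear function has the form $f(x,y)=f'(x)+f''(y)$. Conversely, a function on the nodes that has this form is linear, because by \eqref{eq:L} its multiset of increments depends neither on $x$ nor on $y$. The real linear functions therefore form a vector space. Modulo the constants its dimension is at most $k$, and we call this the {\em dimension} of the pattern.

\begin{proposition}\label{prop:flat}
Let $\kappa$ be a pattern with an infinite diagram. Then some limit of translates of $\kappa$ has a linear function $f$ onto $\Z^d$, for some $d\geq1$, such that all fibers of $f$ are finite sets of nodes.
\end{proposition}
\begin{proof}
All limits of translates of $\kappa$ have an infinite diagram. Replace $\kappa$ by such a limit of largest dimension. Let the coordinates of $f$ be a basis of its real linear functions modulo the constants, and let $S$ be the multiset of increments of $f$. The image of $f$ is a coset of the group generated by $S$, which is isomorphic to some $\Z^d$. So it suffices to show that the fibers of $f$ are finite. Suppose that one of them is infinite.

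For $\sigma\in S$, let $L^\sigma$ be the part of $L$ that consists of the steps with increment $\sigma$. These matrices commute. Indeed, fix $(x,y)\in R_i$ and count the pairs $(x',y')\in R_j$ such that the step from $x$ to $x'$ has increment $\sigma$ and the step from $y$ to $y'$ has increment $\tau$. Moving $x$ first gives $(L^\sigma L^\tau)_{ij}$, and moving $y$ first gives $(L^\tau L^\sigma)_{ij}$. Consequently the increments of a walk in the diagram can be permuted at will without changing its ends.

Take a shortest path between two distant nodes $i,i'$ with $f(i)=f(i')$. If it uses $\sigma$ exactly $r_\sigma$ times, give these steps the labels $1/r_\sigma,2/r_\sigma,\dots,1$, and sort all steps by label. When label $\ell$ is reached, $\sigma$ has been used $\ell r_\sigma$ times, up to an error of at most $1$. Since $\sum r_\sigma\sigma=0$, the function $f$ stays within a fixed distance of $f(i)$ along the new path, which is still a shortest path. Apply Lemma \ref{lem:tight} to such paths, with the distance from $i$ as the Lipschitz function. We obtain a pattern with a tight function $\delta$ and with a linear function $f$ that has increments $S$ and is bounded on the pairs $(x_r,o)$.

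Next, we make $\delta$ linear. The operator $P=L/k$ acts by $P\delta(x,y)=\frac1k\sum_{y'\sim y}\delta(x,y')$, so it preserves the convex set of tight functions. Let $\delta_N=\frac1N\sum_{l<N}P^l\delta$. The values of $P\delta_N-\delta_N=(P^N\delta-\delta)/N$ at neighbors differ by at most $2/N$. After replacing $\delta$ by a limit of the $\delta_N$, we may therefore assume that $P\delta-\delta$ is constant. Then, for each $x$,
$$g_x(y)=\delta(x,y)-\delta(o,y)$$
is a bounded harmonic function on $T$. Along the simple random walk $(y_l)$ on $T$ it is a bounded martingale, so the expectation of $|g_x(y_{l+r})-g_x(y_l)|^2$ tends to $0$ as $l\to\infty$. Each vertex at distance $r$ from $y_l$ equals $y_{l+r}$ with conditional probability at least $k^{-r}$. Hence for every $R$ there is a vertex $y$ such that all $g_x$ with $\dist(x,o)\leq R$ vary by at most $1/R$ on the ball of radius $R$ around $y$.

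Translate the second coordinate so that this $y$ becomes $o$, and let $R\to\infty$. In the limit, $\delta(x,y)-\delta(o,y)$ does not depend on $y$, so $\delta$ is linear, and $\delta(x_r,o)=r$. The function $f$ still has increments $S$, so its coordinates are still independent modulo the constants. It is also still bounded on the pairs $(x_r,o)$, because $f(x_r,y)-f(o,y)$ does not depend on $y$. So the limit has a larger dimension than $\kappa$, a contradiction.
\end{proof}

\subsection{Strands and large eigenvalues}
Let $f$ be as in Proposition \ref{prop:flat}, with increments $S$. We denote by $S_N\subset\Z^d$ the set of sums of at most $N$ increments. Consider the matrix indexed by $S_N$ whose $(p,q)$-entry is the multiplicity of $q-p$ in $S$. It is irreducible, and we let $\la_N$ be its Perron eigenvalue. We will compare $\la_N$ with $a+2\sqrt b$, the spectral radius of $T$. For distance-regular graphs the corresponding comparison is that of the guide points in \cite[Sec.~3]{BDKM}.

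\begin{proposition}\label{prop:dichotomy}
Let $\kappa$ be a pattern with a linear function $f$ onto $\Z^d$, $d\geq1$, whose fibers are finite. Then $\la_N>a+2\sqrt b$ for some $N$, or $Q(\kappa)$ contains a strand.
\end{proposition}
\begin{proof}
The function $\xi\mapsto\sum_{\sigma\in S}e^{\langle\xi,\sigma\rangle}$ on $\R^d$ tends to infinity with $\xi$. Let $\la$ be its minimum, attained at $\xi$. The random walk on $\Z^d$ with step probabilities $e^{\langle\xi,\sigma\rangle}/\la$ has mean zero. After $N$ steps it is within $O(\sqrt N)$ of the origin with probability at least $1/2$, and from there it returns in $O(\sqrt N)$ steps with probability $e^{-O(\sqrt N)}$. So for infinitely many $N$, at least $\la^Ne^{-O(\sqrt N)}$ sequences of $N$ increments have sum $0$. This number is at most $\la_N^N$, and hence $\sup_N\la_N\geq\la$. We may thus assume that $\la\leq a+2\sqrt b$.

The positive function $w(x)=e^{\langle\xi,f(x,o)\rangle}$ on $T$ is an eigenfunction with eigenvalue $\la$. For a vertex $x$ on a line $\ell$, put $\rho(x,\ell)=\sum_{z\in\ell}w(z)/w(x)$. Then
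$$\sum_{\ell\ni x}\rho(x,\ell)=\la+u+1,\qquad\sum_{x\in\ell}\frac1{\rho(x,\ell)}=1.$$
The function $\rho$ takes finitely many values; let $\rho_->1$ be the smallest and $\rho_+$ the largest. The two equations give $\la+u+1\geq\rho_++u\rho_-$ and $1\geq1/\rho_-+s/\rho_+$. Therefore
$$\la\geq a+\frac{s}{\rho_--1}+u(\rho_--1)\geq a+2\sqrt b.$$
So equality holds throughout, and $\rho_+/\rho_-=\sqrt b$. Moreover, if $\rho(z,\ell)=\rho_-$, then $\rho(x,\ell)=\rho_+$ for the other points $x$ of $\ell$; and if $\rho(x,\ell)=\rho_+$, then $\rho(x,\ell')=\rho_-$ for the other lines $\ell'$ through $x$.

Take such $z$, $\ell$, and $x$. The ratio $w(x')/w(x)$ equals $\sqrt b$ for $x'=z$, it equals $1$ for the $a$ remaining points $x'$ of $\ell$, and it equals $1/\sqrt b$ for the $b$ neighbors $x'$ outside $\ell$. Thus $S$ has exactly one element $\sigma$ with $\langle\xi,\sigma\rangle>0$. As the negative of an increment is an increment, all steps that decrease $w$ have increment $-\sigma$. This includes the steps from $z$ to the other points of $\ell$, so the steps between these points have increment $0$. We conclude that $d=1$ and that, up to sign, $S$ consists of $-1$, $0$, and $1$, with multiplicities $1$, $a$, and $b$.

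Sending a node to its unique lower neighbor maps $f^{-1}(r)$ onto $f^{-1}(r-1)$. These sets are finite, so this map is a bijection for all sufficiently negative $r$. Let $f(x,y)$ be such an $r$, and let $z$ be the neighbor of $x$ with $f(z,y)=r-1$. The $a$ other points $x'$ of the line through $x$ and $z$ have $f(x',y)=r$. The nodes $\kappa(x',y)$ and $\kappa(x,y)$ have the same lower neighbor, so they are equal. Hence this part of the diagram is made of strands.
\end{proof}

\section{Two bounds on the rank of a relation}\label{sec:rank}
In this section $\G$ is a central graph of order $(s,u)$ with $n$ vertices and head $h$, and $H=h-1$. By Lemma \ref{lem:head}, the matrix $A_H$ is a single relation matrix. We first show that relations just beyond it have large rank.

\begin{proposition}\label{prop:lower}
For every $p\geq1$ there is an $\ep>0$, depending only on $s$, $u$, and $p$, such that the following holds if $h$ is large enough. If $M$ is the sum of a nonempty set of relation matrices $B_i$ with $H<|i|\leq H+p$, then $\rk M\geq\ep n/H^2$.
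\end{proposition}
\begin{proof}
The sizes of neighboring relations differ by a factor of at most $k$. Hence $\|M\|\geq2\eta\|A_H\|$, where $\eta=k^{-p/2}/2$.

Let $Z$ be the compact set of those $\theta\in[-k,k]$ for which $|\theta-a|\geq2\sqrt b$. On $Z$ the root $\alpha$ is real, and $\theta\mapsto1/\alpha$ is continuous and injective. By the Weierstrass theorem there is a polynomial $\pi(z)=\sum_l\pi_lz^l$ such that $|(1+\theta)^p-\pi(1/\alpha)|\leq\eta$ on $Z$. We assume that $H>\deg\pi$. The first equation of \eqref{eq:roots} shows that $v_{H-l}=\alpha^{-l}v_H+O(b^{H/2})$ on $Z$ for $l\leq\deg\pi$. For the other $\theta\in[-k,k]$ we have $|\alpha|=\sqrt b$, and the same equation gives $v_r=O(rb^{r/2})$. So there are real functions $g_1$ and $g_2$ on $[-k,k]$, with $g_1=0$ outside $Z$, such that
$$(1+\theta)^pv_H=\sum_l\pi_lv_{H-l}+g_1v_H+g_2,\qquad|g_1|\leq\eta,\qquad|g_2|\leq CHb^{H/2}.$$
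Here $C$ depends only on $s$, $u$, and $p$.

Substitute $A$ for $\theta$ and take the inner product with $M$. We have $(I+A)^pA_H\geq M$ entrywise, and $\langle M,A_{H-l}\rangle=0$. The sum of the singular values of $M$ is at most $\sqrt{\rk M}\,\|M\|$. Therefore
$$\|M\|^2\leq\eta\|M\|\,\|A_H\|+CHb^{H/2}\sqrt{\rk M}\,\|M\|.$$
It follows that $CHb^{H/2}\sqrt{\rk M}\geq\eta\|A_H\|\geq\eta\sqrt{nb^H}$.
\end{proof}

For the upper bound we use the familiar fact that a $(0,1)$-matrix whose ones are partitioned into $r$ rectangles has rank at most $r$ (cf.~\cite{MS}).

\begin{proposition}\label{prop:upper}
Let $\kappa$ and $f$ be as in Proposition \ref{prop:dichotomy}, and suppose that $\la=\la_N>a+2\sqrt b$. Put $\gamma=\la-a-\sqrt b$, so that $\gamma>\sqrt b$. Suppose that $f^{-1}(S_{2N+1})$ occurs in the diagram of $\G$ among the nodes $i$ with $|i|\leq H+p$. Let $M$ be the sum of the relation matrices that correspond to $f^{-1}(0)$. Then
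$$\rk M\leq Cn(b/\gamma^2)^H,$$
where $C$ does not depend on $\G$.
\end{proposition}
\begin{proof}
Transport $f$ to the corresponding nodes of the diagram of $\G$, so that $f(x,y)$ is defined for certain pairs of vertices of $\G$. Lemma \ref{lem:square} applies at every pair with $f(x,y)\in S_{2N}$.

Let $f(x,y)=0$. Let $\widetilde X$ be the connected component of $x$ in the subgraph induced on $\{x':f(x',y)\in S_N\}$, and let $\widetilde Y$ be that of $y$ in $\{y':f(x,y')\in S_N\}$. We claim that
\begin{equation}\label{eq:add}
f(x',y')=f(x',y)+f(x,y')\qquad(x'\in\widetilde X,\ y'\in\widetilde Y).
\end{equation}
This is clear if $x'=x$ or $y'=y$. Otherwise, let $x''$ precede $x'$ on a shortest path from $x$ in $\widetilde X$, and let $y''$ precede $y'$ likewise. By induction, \eqref{eq:add} holds for $(x'',y'')$, $(x',y'')$, and $(x'',y')$. In particular $f(x'',y'')\in S_{2N}$, and Lemma \ref{lem:square} gives the claim.

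Let $X=\{x'\in\widetilde X:f(x',y)=0\}$ and $Y=\{y'\in\widetilde Y:f(x,y')=0\}$. By \eqref{eq:add}, $M$ equals $1$ on $X\times Y$. If $(x',y')\in X\times Y$, then $f(\cdot,y')=f(\cdot,y)$ on $\widetilde X$ and $f(x',\cdot)=f(x,\cdot)$ on $\widetilde Y$. So the rectangle defined by $(x',y')$ contains $X\times Y$. It then contains $(x,y)$, and by symmetry the two rectangles are equal. Thus the rectangles partition the ones of $M$.

We now show that they are large. Let $g>0$ be the Perron eigenvector on $S_N$. Put $w(z)=g(f(z,y))$ for $z\in\widetilde X$, and $w(z)=0$ elsewhere. Then $Aw=\la w$ on $\widetilde X$, so $Aw\geq\la w$ everywhere. The sums $w_r=(A_rw)(x)$ therefore satisfy
$$w_1\geq\la w_0,\qquad w_2\geq(\la-a)w_1-kw_0,\qquad w_{r+1}\geq(\la-a)w_r-bw_{r-1}\quad(2\leq r<H).$$
Since $\la\sqrt b>a\sqrt b+2b\geq k$, we get $w_2\geq\gamma w_1$. Since $b/\gamma<\sqrt b$, induction gives $w_{r+1}\geq\gamma w_r$ for $1\leq r<H$. The function $w$ is bounded by $\max g$, and $w_0=g(0)$. Hence $|\widetilde X|$ is at least a positive constant times $\gamma^H$. Every vertex of $\widetilde X$ is within distance $N$ of $X$, as we see by lifting a walk to $0$ in $S_N$. So $|X|$ is also at least a positive constant times $\gamma^H$, and the same holds for $|Y|$.

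Finally, $M$ has $O(nb^{H+p})$ ones. The number of rectangles is therefore $O(nb^H/\gamma^{2H})$.
\end{proof}

\section{The diagram beyond the head}\label{sec:shape}
The two bounds of the previous section are incompatible when the head is long. This will leave almost no freedom for the diagram. We call a node $i$ {\em plain} if $L_{ii}=a$ and there are exactly two nodes $j\neq i$ with $L_{ij}>0$, both of which satisfy $L_{ij}L_{ji}=b$.

\begin{proposition}\label{prop:shape}
Let $\G_1,\G_2,\dots$ be central graphs of order $(s,u)$ whose heads $h_\nu$ tend to infinity. Then there is a subsequence along which the number of nodes that are not plain is bounded.
\end{proposition}
\begin{proof}
Put $H_\nu=h_\nu-1$. Lift $\G_\nu$ to a pattern $\kappa_\nu$ in which $(o,o)$ lies over a pair at distance $H_\nu$, and let $\delta_\nu(i)=|i|-H_\nu$. We may assume that $(\kappa_\nu,\delta_\nu)$ converges to $(\kappa,\delta)$. Call a path in $Q(\kappa)$ {\em ascending} if $\delta$ increases at each step, and call a node {\em narrow} if it has exactly one neighbor with larger $\delta$ and exactly $b$ neighbors with smaller $\delta$. We claim that every infinite ascending path from $\kappa(o,o)$ contains a narrow node.

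Let $P$ be such a path. Apply Lemma \ref{lem:tight} to longer and longer segments of $P$ that start farther and farther out. This gives a pattern $\kappa'$ with a tight function, such that every finite set of nodes of $Q(\kappa')$ occurs in the part of $Q(\kappa)$ where $\delta>0$. Let $\kappa''$ be a limit of translates of $\kappa'$ as in Proposition \ref{prop:flat}. Every finite set of nodes of $Q(\kappa'')$ occurs in $Q(\kappa')$. Hence it occurs in the diagram of $\G_\nu$, for all large $\nu$, among the nodes $i$ with $H_\nu<|i|\leq H_\nu+p$, where $p$ does not depend on $\nu$. If $\kappa''$ had $\la_N>a+2\sqrt b$ for some $N$, then Propositions \ref{prop:lower} and \ref{prop:upper} would give $\ep/H_\nu^2\leq C(b/\gamma^2)^{H_\nu}$ for all large $\nu$, which is false. By Proposition \ref{prop:dichotomy}, $Q(\kappa'')$ contains a strand. So $Q(\kappa')$ contains a strand $i_0,\dots,i_4$.

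For $y\in T$, let $P_y$ be the sequence of nodes $\kappa'(x_r,y)$, $r\in\Z$. By tightness, it is a two-way infinite path without repeated nodes. If it meets $\{i_1,i_2,i_3\}$, then it must run through the whole strand. If $P_y$ contains $i_2$ and $y'\sim y$, then $P_{y'}$ meets $\{i_1,i_2,i_3\}$, so it also contains $i_2$. Every node lies on some $P_y$, and $T$ is connected. Therefore $P_o$ runs through the strand.

By the last part of Lemma \ref{lem:tight}, it follows that $P$ runs through a strand of $Q(\kappa)$ on which $\delta>1$. This strand also occurs in the diagram of $\G_\nu$ for large $\nu$, at distances greater than $h_\nu$. By Lemma \ref{lem:head}(ii), $P$ cannot traverse it in the order $i_0,\dots,i_4$. So $P$ traverses it in the opposite order, and its middle node is narrow. This proves the claim.

By K\"onig's lemma there is a $J$ such that every ascending path of length $J$ from $\kappa(o,o)$ contains a narrow node. The same is then true for $\kappa_\nu$ if $\nu$ is large. Fix such a $\nu$, and let $Q_r$ be the set of nodes $i$ of the diagram of $\G_\nu$ with $|i|=r$. Since $Q_{H_\nu}$ is a single node, \eqref{eq:mono} yields
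$$b(i)\leq1\quad\text{and}\quad c(i)\geq b\qquad\text{whenever }|i|\geq H_\nu+J.$$
Consequently, for $r\geq H_\nu+J$ the numbers $|Q_r|$ do not increase, and they are at most $k^J$.

Suppose that $r>H_\nu+J$ and $|Q_{r-1}|=|Q_r|=|Q_{r+1}|>0$. Then passing to the upper neighbor gives bijections $Q_{r-1}\to Q_r\to Q_{r+1}$. Let $i\in Q_r$ and $(x,y)\in R_i$, and let $z$ be the unique neighbor of $y$ at distance $r+1$ from $x$. The $a$ other points $y'$ of the line through $y$ and $z$ are at distance $r$ from $x$. The node of $(x,y')$ has the same upper neighbor as $i$, so it equals $i$. As $c(i)\geq b$, the remaining $b$ neighbors of $i$ are in $Q_{r-1}$, and they all coincide. It follows that all nodes of $Q_r$ are plain if $r\geq H_\nu+J+2$ and the five sets $Q_{r-2},\dots,Q_{r+2}$ have the same size. By Lemma \ref{lem:head}(i), the nodes $i$ with $2\leq|i|<H_\nu$ are plain too. The number of remaining nodes is bounded in terms of $k$ and $J$.
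\end{proof}

\section{The Bannai--Ito conjecture in commutative schemes}\label{sec:main}

\subsection{A bound on the head}
The {\em Mahler measure} of a polynomial is the absolute value of the product of its leading coefficient and its roots outside the unit circle. The {\em height} of an algebraic number is the logarithm of the Mahler measure of its minimal polynomial over $\Z$, divided by its degree. We need the following result of Bilu.

\begin{proposition}\cite[Thm.~1.1]{Bilu}\label{prop:bilu}
Let $\zeta_1,\zeta_2,\dots$ be algebraic numbers whose degrees tend to infinity and whose heights tend to zero. For every bounded continuous function on $\mathbb{C}\setminus\{0\}$, the average over the conjugates of $\zeta_\nu$ tends to the average over the unit circle.
\end{proposition}

The next theorem may be viewed as a Feit--Higman theorem for central graphs. For earlier results on distance-regular graphs that consist almost entirely of the head and its mirror image, see Bang, Koolen, and Moulton \cite{BKM}.

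\begin{theorem}\label{thm:head}
Let $su\geq2$. The head of a central graph of order $(s,u)$ is bounded by a function of $s$ and $u$.
\end{theorem}
\begin{proof}
Suppose not. By Proposition \ref{prop:shape}, there is a sequence of central graphs $\G$ of order $(s,u)$ whose heads tend to infinity, each with at most $C$ nodes that are not plain. We will compute the average of
$$\phi(\theta)=(\theta-a)^2-2b$$
over the spectrum in two ways.

The matrix $L$ represents multiplication by $A$ on the algebra of the scheme, so it has the same distinct eigenvalues as $\G$. It is similar to the symmetric matrix $\widetilde L$ with entries $\sqrt{L_{ij}L_{ji}}$. Put $K=(\widetilde L-aI)/\sqrt b$. The row of $K$ of a plain node has two entries $1$, and its other entries are $0$. By interlacing, at most $2C$ eigenvalues of $K$ lie outside $[-2,2]$. Multiplying the other rows by $\sqrt b$ shows that the coefficients of $b^C\det(zI-K)\det(zI+K)$ are algebraic integers. This polynomial equals $b^C\prod_\theta(z^2-(\theta-a)^2/b)$, where $\theta$ runs over the eigenvalues of $L$ with their multiplicities in $L$. So its coefficients are also rational. Substituting $z+2+z^{-1}$ for $z^2$, we find that
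$$\Psi(z)=b^C\prod_\theta\Big(z^2-\frac{\phi(\theta)}{b}z+1\Big)\in\Z[z].$$
The roots of a factor lie on the unit circle if $|\theta-a|\leq2\sqrt b$, and in the interval $[1/(4k^2),4k^2]$ otherwise. Hence the Mahler measure of $\Psi$ is at most $b^C(4k^2)^{2C}$, and the same bound holds for its divisors in $\Z[z]$.

For every eigenvalue $\theta$ we thus have $\phi(\theta)=b(\zeta+\zeta^{-1})$ for some root $\zeta$ of $\Psi$. The height of $\zeta$ is $O(1/\deg\zeta)$, its conjugates lie in a fixed annulus, and $\deg\theta\leq2\deg\zeta$. The function $z+z^{-1}$ has average $0$ on the unit circle. By Proposition \ref{prop:bilu}, for every $\ep>0$ there is therefore an $e$, independent of $\G$, such that if $\deg\theta>e$, then the average of $\phi$ over the conjugates of $\theta$ is at most $\ep$ in absolute value. Conjugate eigenvalues of $\G$ have the same multiplicity. So the eigenvalues of degree greater than $e$ contribute at most $\ep$, in absolute value, to $\frac1n\tr\phi(A)$.

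There are only finitely many algebraic integers $\theta$ of degree at most $e$ with all conjugates in $[-k,k]$. We claim that $m(\theta)/n\to0$ for each of them, except possibly for $\theta=-u-1$. Let $E$ be the projection onto the eigenspace of $\theta$. Bessel's inequality gives
$$m(\theta)=\|E\|^2\geq\sum_{r=1}^h\frac{\langle E,A_r\rangle^2}{\|A_r\|^2}=\frac{m(\theta)^2}{n}\sum_{r=1}^h\frac{v_r(\theta)^2}{kb^{r-1}}.$$
So the claim holds for $\theta$ unless $v_r(\theta)=o(b^{r/2})$. In that case the second equation of \eqref{eq:roots} forces $v_2=\beta v_1$, that is, $\theta\alpha=k$. Then $v_r=\beta^{r-1}\theta$ with $\theta\neq0$, so $|\beta|<\sqrt b<|\alpha|$. The equation $\theta\alpha=k$ can be written as $(\alpha-1)(\alpha+s)=0$. Hence $\alpha=-s$ and $\theta=-u-1$, as claimed.

Since $\phi(-u-1)=s^2+u^2$, we conclude that along our sequence
\begin{equation}\label{eq:limit}
\frac1n\tr\phi(A)-\frac{m(-u-1)}{n}(s^2+u^2)\longrightarrow0.
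\end{equation}
On the other hand,
$$\frac1n\tr\phi(A)=k+a^2-2b=\frac{s^2(s-u)-(b-1)}{s+1}.$$
If $N$ is the point-line incidence matrix, then $A+(u+1)I=NN^{\top}$. There are $n(u+1)/(s+1)$ lines, so $m(-u-1)/n\geq(s-u)/(s+1)$. The expression in \eqref{eq:limit} is therefore at most $-(b-1)/(s+1)$. This is a contradiction, because $b\geq2$.
\end{proof}

\subsection{$t$-Walk-regular graphs}
To pass from the head to arbitrary intersection numbers, we use Ivanov's extension of a theorem of Macpherson \cite{Mac} on distance-transitive graphs (see also \cite[Sec.~5.9]{BCN}).

\begin{proposition}\cite{Iv}\label{prop:ivanov}
Every connected infinite distance-regular graph with finite valency is a tree of cliques $T(s,u)$ with $s,u\geq1$.
\end{proposition}

We can now prove our main result.

\begin{theorem}\label{thm:main}
For every $k\geq3$ there is an integer $t(k)$ with the following property. Let $\G$ be a connected graph with valency $k$ that is a union of relations of a commutative association scheme or, more generally, a central graph with valency $k$. If $\G$ is distance-regular up to distance $t$, then $t<t(k)$. In particular, $\G$ is not $t(k)$-walk-regular.
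\end{theorem}
\begin{proof}
Suppose that there are such graphs $\G_\nu$ with $t\to\infty$, and choose a vertex in each. After passing to a subsequence, we may assume that for every $r$ the intersection numbers $c_r,a_r,b_r$ and the rooted ball of radius $r$ are eventually constant. The union of these balls is a connected infinite distance-regular graph with the limiting intersection numbers. By Proposition \ref{prop:ivanov} it is some $T(s,u)$, and $su\geq2$ because $k\geq3$. So for large $\nu$ the graph $\G_\nu$ has $c_2=1$ and $a_1=s-1$, which means that it has order $(s,u)$. Moreover, for every $r\geq1$ it eventually has $b_1=\dots=b_r=su$, and then its head is at least $r$. This contradicts Theorem \ref{thm:head}.
\end{proof}

Recall from \cite{DKP} that a scheme is {\em $t$-partially metric} with respect to a connected symmetric relation if the distance-$r$ graphs of this relation are relations of the scheme for $1\leq r\leq t$. Such a relation is distance-regular up to distance $t$, and so is every regular graph with girth at least $2t+2$. We thus obtain the following, where the last part is the theorem of Bang, Dubickas, Koolen, and Moulton \cite{BDKM}.

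\begin{corollary}
Let $k\geq3$.
\begin{enumerate}[{\rm (i)}]
\item A connected graph with valency $k$ in a commutative association scheme has girth at most $2t(k)+1$.
\item No commutative association scheme is $t(k)$-partially metric with respect to a relation with valency $k$.
\item A distance-regular graph with valency $k$ has diameter less than $t(k)$. In particular, there are finitely many such graphs.
\end{enumerate}
\end{corollary}

The polygons show that $k\geq3$ is necessary. Commutativity cannot be dropped from Theorem \ref{thm:main} or from (i). Indeed, every Cayley graph is a union of relations of the scheme of the regular action of its group, and there are cubic Cayley graphs with arbitrarily large girth.

We close with the limitations of the result. Because of the compactness arguments, our proof gives no explicit value for $t(k)$. Unlike Weiss's theorem, it also leaves open whether the bound can be taken independent of $k$. This is unknown even for distance-regular graphs, whose girth is conjectured to be at most $12$ (see \cite[Sec.~18]{DKT}). Nor do we bound $t$ for $t$-walk-regular graphs that are not central. Finally, the coclique extensions of the polygons show that a fixed valency allows infinitely many $1$-partially metric symmetric schemes. In view of the gap between $1$- and $2$-walk-regular graphs found in \cite{CDKP}, we ask whether there are only finitely many $2$-partially metric commutative schemes for each valency $k\geq3$.

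\end{document}
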